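\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\GR}{GR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
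\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}

\title[Asymptotic partition rank]{On the asymptotic partition rank of tensors over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{15A69, 20C30, 20G05, 68Q17}
\keywords{Partition rank, slice rank, analytic rank, Kronecker powers, asymptotic spectrum, Steinberg module}

\begin{document}
\begin{abstract}
We determine the exponential growth rate of the partition rank of the Kronecker powers of a tensor, in every order and over every field, finite fields included. The rate exists, and it is the minimum of a family of universal spectral points indexed by noncrossing weightings of the bipartitions. Over the complex numbers these are the upper quantum functionals. In particular, crossing bipartitions never lower the rate, and for symmetric tensors the rate is that of the slice rank. The main estimate bounds the number of generators needed for the intersection of two multilinear ideals. It lets us uncross decompositions and make them invariant under a finite group at small cost. Steinberg idempotents replace the semisimplicity of the symmetric group, and a contraction then removes a block of Kronecker factors with subexponential loss. The same formula gives the growth rates of the geometric rank and the analytic rank.
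\end{abstract}
\maketitle

\section{Introduction}

\subsection{Slice rank and partition rank}
Let $K$ be a field, let $k\ge2$, and put $d:=k-1$. A \emph{tensor} is an element $T\in V_1\otimes\cdots\otimes V_k$, where the \emph{legs} $V_j$ are finite-dimensional $K$-vector spaces. We record a bipartition of $[k]:=\{1,\ldots,k\}$ by its part not containing $k$. Bipartitions are thus indexed by the set $\cS$ of nonempty subsets of $[d]$. For $S\in\cS$, put $V_S:=\bigotimes_{j\in S}V_j$, and let $\rk_S(T)$ be the rank of $T$ as a matrix in $V_S\otimes V_{[k]\setminus S}$. The \emph{partition rank} of $T$ is
\[ \PR(T):=\min\Bigl\{\sum_{S\in\cS}\rk_S(T_S):T=\sum_{S\in\cS}T_S\Bigr\}. \]
Allowing only the singletons and $S=[d]$ gives the \emph{slice rank} $\SR(T)$.

The slice rank comes from Tao's formulation \cite{tao} of the solution of the cap set problem \cite{eg}. Naslund introduced the partition rank, and showed that the unit tensor $\langle s\rangle:=\sum_{i=1}^se_i^{\otimes k}$ has partition rank $s$ (cf. \cite{naslund}). The two ranks differ for $k\ge4$. For instance, the $4\times4$ determinant has partition rank $3$ and slice rank $4$ (cf. \cite{lm}).

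\subsection{The asymptotic problem}
The \emph{Kronecker product} $T\boxtimes T'$ is $T\otimes T'$, regarded as a tensor with legs $V_j\otimes V'_j$. In problems such as the cap set problem, the relevant tensor is a large Kronecker power over a finite field. This leads to the following question.

\begin{problem}\label{prob}
Let $T$ be a tensor over a field $K$. Does $\PR(T^{\boxtimes n})^{1/n}$ converge, and what is its limit?
\end{problem}

The partition rank is neither submultiplicative nor supermultiplicative, so convergence is not formal. The natural terms for an answer are Strassen's \emph{universal spectral points} (cf. \cite{strassen}). These are the functions from tensors to $\R_{\ge0}$ that are additive under direct sums, are multiplicative under $\boxtimes$, take the value $1$ on $\langle1\rangle$, and do not increase when linear maps are applied to the legs.

We say that $S,S'\in\cS$ \emph{cross} if they meet and neither contains the other. We call a family $\cC\subseteq\cS$ \emph{noncrossing} if no two of its members cross. Let $\Theta$ be the set of probability vectors on $\cS$ with noncrossing support.

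\subsection{Known results in characteristic zero and in positive characteristic}
Over $\mathbb C$, Christandl, Vrana and Zuiddam attached to each $\theta\in\Theta$ an \emph{upper quantum functional}. They proved that the functionals supported on slices are spectral points whose minimum is the asymptotic slice rank. For the partition rank they obtained an upper bound (cf. \cite[Theorem 5.3 and Corollary 5.7]{cvz}). Sakabe, Do\u gan and Walter identified the slice functionals with Strassen's support functionals (cf. \cite{sdw}). Botero, Christandl, Fraser, Leigh and Nieuwboer showed that the upper and lower quantum functionals differ for all other $\theta\in\Theta$, and raised the comparison of the asymptotic partition rank with the asymptotic slice rank (cf. \cite[Section 1]{bcfln}). Vrana and Zuiddam then proved that every noncrossing upper quantum functional is a spectral point (cf. \cite[Section 6]{vz}).

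In positive characteristic, even the convergence for the slice rank was recorded as unknown in \cite{bclsz}. Alman, Li and Pratt determined the asymptotic commutative rank of $3$-tensors over every field by means of Harder--Narasimhan filtrations (cf. \cite{alp}). Lifting to characteristic zero is studied in \cite{qchen}, and Yan and Gan determined the growth rate of the slice rank modulo powers of a prime (cf. \cite{yg}). We know of no solution of Problem~\ref{prob} in positive characteristic for $k\ge4$, which is where bipartitions begin to cross.

\subsection{The main statement}
For $\theta\in\Theta$, define
\[ \mu_\theta(T):=\min\Bigl\{\sum_i\prod_{S\in\cS}\rk_S(T_i)^{\theta_S}:T=\sum_iT_i,\ T_i\ne0\Bigr\}. \]
Since each $\rk_S$ is multiplicative, $\mu_\theta$ is submultiplicative. We may therefore put
\[ F^\theta(T):=\lim_{n\to\infty}\mu_\theta(T^{\boxtimes n})^{1/n}=\inf_{n\ge1}\mu_\theta(T^{\boxtimes n})^{1/n}. \]
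Over $\mathbb C$ this is the upper quantum functional; see Remark~\ref{rem:quantum}. Like that functional, it is defined through all the powers of $T$. We do not claim a formula for it in terms of a single copy.

\begin{theorem}\label{thm:main}
Let $K$ be an arbitrary field. For every tensor $T$ over $K$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\PR(T^{\boxtimes n})^{1/n}=\min_{\theta\in\Theta}F^\theta(T).
\end{equation}
The functions $F^\theta$ are universal spectral points, and they are unchanged by algebraic extensions of $K$. Consequently, the limit is supermultiplicative in $T$, and it is achieved by decompositions that use a single noncrossing family of bipartitions.
\end{theorem}

The same limit is obtained for the geometric rank and, over a finite field, for the analytic rank (Corollary~\ref{cor:analytic}). For symmetric and alternating tensors it equals the asymptotic slice rank (Corollary~\ref{cor:symmetric}). On powers of such tensors, the partition rank method therefore has no exponential advantage over the slice rank method.

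The proof is organized around a cancellation statement. From a decomposition of $Y\boxtimes T^{\boxtimes m}$ we construct a decomposition of $Y$ whose ranks are divided by the $m$th power of the right side of \eqref{eq:main}, up to a factor $e^{o(m)}$. We first make the decomposition invariant under $\fS_m$, and then contract it against large simple $\fS_m$-modules. In characteristic zero, Chen and Yuan use contractions against irreducible Specht modules, with an error sublinear in the auxiliary degree, to prove tensor semistability of Hermitian bundles (cf. \cite[Section 6]{cy}). The use of large Specht modules to bound ranks is found in \cite{cvz}. Here there are two further difficulties.

First, crossing bipartitions interact, and no inner product is available to separate them. Section~\ref{sec:intersection} proves an approximate bound for the generators of an intersection of multilinear ideals. It combines the extraction of decompositions by differentiation, as in \cite{cm,mz}, with a regularization in the sense of \cite{lz}. Intersections of slice rank decompositions were studied by Karam \cite{karam}. Section~\ref{sec:invariant} deduces the existence of invariant decompositions.

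Second, in characteristic $p$ we have no subexponential bound for the length of the $\fS_m$-module $V^{\otimes m}$. Indeed, decomposition numbers for partitions with three rows are conjectured to grow exponentially (cf. \cite{lw}). Section~\ref{sec:steinberg} passes to Steinberg blocks, where the length is small, and shows that only a polynomial factor is lost in doing so. Section~\ref{sec:contraction} proves cancellation for one noncrossing family, and Section~\ref{sec:all} combines the families.

\section{Preliminaries on covers and noncrossing functionals}

\subsection{Covers and multilinear ideals}
Inequalities between vectors are understood coordinatewise. A vector of ranks indexed by a subfamily of $\cS$ is extended by zero. In particular, for $g\in\R^{\cC}$, the vector $e^g$ has entries $e^{g_S}$ on $\cC$ and vanishes elsewhere.

\begin{definition}
Let $r\in\R_{\ge0}^{\cS}$. We call a tensor $X$ \emph{$r$-covered} if $X=\sum_SX_S$ with $\rk_S(X_S)\le r_S$ for every $S\in\cS$.
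\end{definition}

Covers add under sums of tensors and are preserved by linear maps on the legs. In particular, they are unaffected by enlarging the legs. If all entries of $r$ are less than one, then only the zero tensor is $r$-covered.

\begin{definition}
An \emph{ideal} is a family $I=(I_S)_{S\in\cS}$ of subspaces $I_S\subseteq V_S$ such that each $I_S$ contains
\[ I_S^<:=\sum_{\varnothing\ne A\subsetneq S}I_A\otimes V_{S\setminus A}. \]
Put $\beta_S(I):=\dim(I_S/I_S^<)$. For a tensor $X$, we write $X\in I$ if $X\in I_{[d]}\otimes V_k$.
\end{definition}

We call the elements of $V_S$ \emph{forms of degree $S$}, and write $(\cA)$ for the ideal generated by a list $\cA$ of forms. A minimal generating list of $I$ has $\beta_S(I)$ forms of degree $S$. Hence $\beta(I+J)\le\beta(I)+\beta(J)$, and $X$ is $r$-covered if and only if $X\in I$ for some ideal with $\beta(I)\le r$.

A maximal noncrossing family $\cC$ contains $[d]$ and all singletons. For $S\in\cC$ with $|S|\ge2$, the maximal members of $\cC$ properly contained in $S$ form a partition of $S$. We call them the \emph{children} of $S$.

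\begin{example}
For $k=3$, the family $\cS$ is noncrossing. For $k=4$, there are three maximal noncrossing families. Each contains exactly one of $\{1,2\}$, $\{1,3\}$ and $\{2,3\}$.
\end{example}

\subsection{Elementary bounds and extension of scalars}\label{subsec:elementary}
A weighted geometric mean is at least the smallest of its terms. Therefore
\begin{equation}\label{eq:upper}
\PR(X)\le\mu_\theta(X),
\end{equation}
and the decomposition that shows this uses only the support of $\theta$.

Let $\overline K$ be an algebraic closure of $K$. An optimal decomposition for $\mu_\theta(T^{\boxtimes m})$ over $\overline K$ is defined over a finite extension $K'$, and so are its Kronecker powers. Applying a $K$-linear retraction $K'\to K$ to the entries of a tensor multiplies each $\rk_S$ by at most $[K':K]$. Thus
\[ \mu_{\theta,K}(T^{\boxtimes mn})\le[K':K]\,\mu_{\theta,\overline K}(T^{\boxtimes m})^n, \]
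and $F^\theta(T)$ is the same over $K$ and over $\overline K$. Since $\PR_{\overline K}\le\PR_K\le\mu_{\theta,K}$, it suffices to prove Theorem~\ref{thm:main} over $\overline K$. Unless stated otherwise, \emph{we assume from now on that $K$ is algebraically closed and that $T\ne0$.}

\subsection{The functionals as support functions}
Fix a maximal noncrossing family $\cC$.

\begin{lemma}\label{lem:refinement}
Let $r^1,\ldots,r^N$ be supported on $\cC$, and suppose that $X$ is $r^i$-covered for every $i$. Then $X$ is a sum of nonzero tensors $X_b$, whose number is bounded in terms of $N$ and $k$, such that for all $b$ and $i$ there is $S\in\cC$ with $\rk_S(X_b)\le Nr^i_S$.
\end{lemma}
\begin{proof}
Choose $W^i_S\subseteq V_S$ of dimension at most $r^i_S$ with $X\in\sum_SW^i_S\otimes V_{[k]\setminus S}$. By induction on $|S|$, we decompose each $V_S$, $S\in\cC$, into a direct sum of \emph{cells}. The tensor products of the cells of the children decompose $V_S$ into blocks; for a singleton there is one block. In each block, order the projections of $W^1_S,\ldots,W^N_S$ by increasing dimension, form the flag of their partial sums, and split this flag into $N+1$ cells. Then $W^i_S$ lies in a sum of cells of dimension at most $Nr^i_S$.

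For every cell $C$ of $V_S$, the space $C\otimes V_{[d]\setminus S}$ is a sum of cells of $V_{[d]}$. The nonzero components of $X$ along the cells of $V_{[d]}$ therefore have the required property.
\end{proof}

Define
\[ \cP_{\cC}(T):=\{g\in\R^{\cC}:T^{\boxtimes m}\text{ fails to be $e^{mg}$-covered for infinitely many }m\}. \]
This set contains every vector with negative entries.

\begin{proposition}\label{prop:support}
If $\theta\in\Theta$ is supported on $\cC$, then
\[ \ln F^\theta(T)=\sup\{\theta\cdot g:g\in\cP_{\cC}(T)\}. \]
\end{proposition}
\begin{proof}
Let $r\in\R_{>0}^{\cC}$ satisfy $\prod_Sr_S^{\theta_S}\ge\mu_\theta(X)$, and take an optimal decomposition $X=\sum_iX_i$. Assign each $X_i$ to a set $S\in\cC$ minimizing $\rk_S(X_i)/r_S$. These minima have sum at most one, so $X$ is $r$-covered. Hence $\theta\cdot g>\ln F^\theta(T)$ implies $g\notin\cP_{\cC}(T)$.

Conversely, let $c$ exceed the supremum, let $\delta>0$, and put $D:=\dim V_{[d]}$. Consider the finitely many $g\in(\delta\mathbb Z\cap[-2\delta,\ln D])^{\cC}$ with $\theta\cdot g\ge c$, and let $N$ be their number. For large $n$, the tensor $T^{\boxtimes n}$ is $e^{ng}$-covered for all of them. Apply Lemma~\ref{lem:refinement}. For a resulting summand $X_b$, put $x_S:=\frac1n\ln\rk_S(X_b)$, and choose $g\in\delta\mathbb Z^{\cC}$ with $x_S-2\delta\le g_S\le x_S-\delta$. If $e^{n\delta}>N$, the lemma forces $\theta\cdot g<c$, so that $\theta\cdot x<c+2\delta$. The number of summands is bounded independently of $n$. Thus $\ln F^\theta(T)\le c+2\delta$.
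\end{proof}

In particular, $\theta\mapsto F^\theta(T)$ is lower semicontinuous on each of the finitely many simplices that make up $\Theta$. The minimum in \eqref{eq:main} is therefore attained.

\section{Intersections of multilinear ideals}\label{sec:intersection}

\subsection{Steep vectors}
Differentiating a generator creates forms of smaller degree. To absorb them, we allow many more generators in small degrees than in large ones.

\begin{definition}
Let $0<\varepsilon\le1$ and $r\in\R_{\ge0}^{\cS}$. Put $R_A:=\sum_{B\supsetneq A}r_B$. We call $r$ \emph{$\varepsilon$-steep} if there is a real number $\nu>0$ such that
\begin{equation}\label{eq:steep}
\forall\,A\in\cS,\quad \nu+2^{d+4}R_A^2/\nu\le\varepsilon r_A.
\end{equation}
We call $r$ \emph{$\varepsilon$-admissible} if it is $\varepsilon$-steep or has noncrossing support.
\end{definition}

Both properties are invariant under positive scaling. More generally, replacing $\nu$ by $c\nu$ shows that, for $c>0$ and $\Lambda^2\varepsilon\le1$,
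\begin{equation}\label{eq:perturb}
r\text{ is $\varepsilon$-steep and }cr\le u\le\Lambda cr\quad\Longrightarrow\quad u\text{ is $\Lambda^2\varepsilon$-steep}.
\end{equation}

\begin{example}\label{ex:steep}
Put $c_0:=1+2^{3d+4}$. For $t\ge c_0$, the vector $r_S:=t^{3^{d-|S|}}$ is $(c_0/t)$-steep. Indeed, one may take $\nu=1$, since $R_A\le2^dr_A^{1/3}$ and $r_A\ge t^3$ for $A\ne[d]$.
\end{example}

\subsection{Taylor expansions at a general zero}
We regard forms as polynomial functions on $\mathbb A:=\prod_{j\le d}V_j^*$. Let $x\in\mathbb A(K)$, with local ring $\cO_x$. For $f\in\cO_x$ and $A\subseteq[d]$, let $f_A\in V_A$ be the part of the Taylor series of $f$ at $x$ that has degree one in the variables of each leg in $A$, and degree zero in the others. Then $f_\varnothing=f(x)$ and
\begin{equation}\label{eq:leibniz}
(fg)_S=\sum_{A\subseteq S}f_A\otimes g_{S\setminus A}.
\end{equation}
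If $u$ is a form of degree $B$, then $u_B=u$, and $u_A=0$ unless $A\subseteq B$. We use the same notation for vector-valued functions.

\begin{lemma}\label{lem:component}
The zero scheme in $\mathbb A$ of a finite list of forms has a nonempty integral open subscheme.
\end{lemma}
\begin{proof}
Suppose that such a subscheme $Z_{i-1}\subseteq\prod_{j<i}V_j^*$ has been found for the forms with degree contained in $[i-1]$. The forms whose degree has largest element $i$ give a system of linear equations on $V_i^*$ with coefficients regular on $Z_{i-1}$. Restrict to the open set where this system has maximal rank. The larger minors vanish identically because $Z_{i-1}$ is reduced. The solution scheme $Z_i$ is therefore a vector bundle over this open set, and the induction continues.
\end{proof}

\subsection{The intersection estimate}
If $P\subseteq V_1$ and $Q\subseteq V_2$, then $(P)\cap(Q)$ needs $\dim P\cdot\dim Q$ generators. The next result says that the bound becomes linear once we work modulo the generators that avoid a given leg.

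\begin{proposition}\label{prop:intersection}
Let $r$ be $\varepsilon$-admissible, let $I$ and $J$ be ideals with $\beta(I),\beta(J)\le r$, and let $j\in[d]$. Let $O$ be the ideal generated by the spaces $I_A+J_A$ with $j\notin A$. Then there are ideals $E$ and $N$ with $\beta(E)\le\varepsilon r$ and $\beta(N)\le3r$ such that
\[ N\subseteq(I+O+E)\cap(J+O+E),\qquad (I\cap J)_{[d]}\subseteq(N+O+E)_{[d]}. \]
\end{proposition}
\begin{proof}
Suppose first that $r$ is supported on a maximal noncrossing family. Its members containing $j$ form a chain $\{j\}=B_1\subsetneq\cdots\subsetneq B_s=[d]$. Denote images modulo $O$ by a bar. A member of the family that lies in $B_{i+1}$ and avoids $j$ is contained in $B_i$ or disjoint from it. Hence $\overline V_{B_{i+1}}=\overline V_{B_i}\otimes\overline V_{B_{i+1}\setminus B_i}$. The space $\overline I_{B_{i+1}}$ contains $\overline I_{B_i}\otimes\overline V_{B_{i+1}\setminus B_i}$ with codimension at most $r_{B_{i+1}}$, and likewise for $J$. So $\overline I\cap\overline J$ needs at most $2r_{B_i}$ new generators at each $B_i$. Let $N$ be generated by lifts of them, and put $E:=0$.

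Suppose now that $r$ is $\varepsilon$-steep, with $\nu$ as in \eqref{eq:steep}. Start with minimal generating lists $\cA$ of $I$ and $\cB$ of $J$, and with $E=N=0$. We modify these data in rounds, keeping the relations
\begin{equation}\label{eq:state}
(\cA)\subseteq I,\quad(\cB)\subseteq J+E,\quad N\subseteq I\cap(J+E),\quad I\cap J\subseteq N+\bigl((\cA)\cap(\cB)\bigr).
\end{equation}

\emph{Redundant forms.} Let $Z$ be given by Lemma~\ref{lem:component} for the list $\cA\sqcup\cB$. A form $w$ whose degree contains $j$ defines a $V_j$-valued function $\nabla w$, its gradient in the $j$th leg. Order these members of $\cA\sqcup\cB$ so that the cardinalities of their degrees do not decrease. Call $w$ \emph{redundant} if, over the function field of $Z$, its gradient lies in the span of the preceding gradients. Choose $x\in Z(K)$ at which the gradients of the other forms are linearly independent. By Cramer's rule, each redundant $w$ satisfies an identity
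\begin{equation}\label{eq:redundant}
\nabla w=\sum_ic_i\nabla w_i+\sum_{u\in\cA\sqcup\cB}u\,g_u,\qquad c_i\in\cO_x,\quad g_u\in V_j\otimes\cO_x,
\end{equation}
where the $w_i$ precede $w$ and are not redundant. Here we used that $\cO_{Z,x}$ is the quotient of $\cO_x$ by the ideal of the listed forms.

\emph{One round.} Suppose that more than $\nu$ forms are redundant. Choose a degree $S$ shared by more than $\nu/2^d$ of them. Adjoin to $\cB$, and to $E$, the forms $u_A$ with $u\in\cA\sqcup\cB$, $\varnothing\ne A\subsetneq S$ and $A\subsetneq\deg u$.

Let $w$ be redundant of degree $S$, and take the Taylor coefficient of \eqref{eq:redundant} indexed by $S\setminus\{j\}$. The left side gives $w$. We have $u(x)=0$ for the forms $u$ in \eqref{eq:redundant}, and $|\deg w_i|\le|S|$. By \eqref{eq:leibniz}, each term on the right is therefore a scalar multiple of some $w_i$ of degree $S$, or a multiple of a form in the enlarged lists whose degree is a proper subset of $S$. Let $\cA'$ and $\cB'$ be the enlarged lists with the redundant forms of degree $S$ deleted. We have shown that each deleted form can be written as
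\[ w=a_w+b_w,\qquad a_w\in(\cA')_S,\quad b_w\in(\cB')_S. \]
Let $N_1$ be generated by the $b_w$ with $w$ deleted from $\cA$, and $N_2$ by the $a_w$ with $w$ deleted from $\cB$. For the enlarged lists, $(\cA)=(\cA')+N_1$ and $(\cB)=(\cB')+N_2$, while $N_1\subseteq(\cB')$ and $N_2\subseteq(\cA')$. The modular law gives
\[ (\cA)\cap(\cB)=N_1+N_2+\bigl((\cA')\cap(\cB')\bigr). \]
Replacing $(\cA,\cB,N)$ by $(\cA',\cB',N+N_1+N_2)$ thus preserves \eqref{eq:state}.

\emph{Termination.} We show by descending induction on $|A|$ that, in any sequence of rounds, at most $3r_A$ forms of degree $A$ ever enter the lists. Assume this for all $B\supsetneq A$. Then there are at most $3\cdot2^dR_A/\nu$ rounds with $S\supsetneq A$, and each adjoins at most $3R_A$ forms of degree $A$. So at most $9\cdot2^dR_A^2/\nu\le r_A$ such forms are added to the initial ones, of which there are at most $2r_A$. The process therefore stops. Each deleted form contributes one generator of the same degree to $N$, so $\beta(N)\le3r$.

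\emph{The last step.} At most $\nu$ forms are now redundant. The module of relations among the gradients over $\cO_{Z,x}$ is generated by the relations \eqref{eq:redundant}. For each of these relations, take the sum of the gradient terms coming from $\cA$. This gives $v_1,\ldots,v_t\in V_j\otimes\cO_x$ with $t\le\nu$.

Let $X\in((\cA)\cap(\cB))_{[d]}$. Express $X$ once through $\cA$ and once through $\cB$, apply $\nabla$, and restrict to $Z$. The terms coming from forms whose degree avoids $j$ vanish on $Z$. The difference of the two expressions is thus a relation among the gradients, whose $\cA$-part is $\nabla X$. Hence
\[ \nabla X=\sum_{i=1}^tc_iv_i+\sum_{u\in\cA\sqcup\cB}u\,g_u \]
for some $c_i\in\cO_x$ and $g_u\in V_j\otimes\cO_x$. Take the Taylor coefficient indexed by $[d]\setminus\{j\}$. It shows that $X$ lies in the ideal generated by the forms $(v_i)_A\in V_{A\cup\{j\}}$ with $j\notin A$, and the forms $u_A$ with $j\notin A\ne\varnothing$. None of these depends on $X$. If $A=\deg u$, then $u_A=u$ lies in $O+E$. Adjoin all the others to $E$; there are at most $\nu+3R_A$ of them in each degree $A$. Since $R_A=0$ or $R_A\ge\nu$, we obtain
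\[ \beta_A(E)\le9\cdot2^dR_A^2/\nu+3R_A+\nu\le\nu+2^{d+4}R_A^2/\nu\le\varepsilon r_A. \]
Together with \eqref{eq:state}, this proves the proposition.
\end{proof}

\subsection{Uncrossing}

\begin{lemma}\label{lem:uncross}
Let $u$ be $\varepsilon$-steep, let $S$ and $S'$ cross, and let $0\le a\le u_S$ and $0\le a'\le u_{S'}$. Suppose that $X$ is covered by $u$ with its $S$-entry lowered to $a$, and also by $u$ with its $S'$-entry lowered to $a'$. Then $X$ is covered by the vector with entries $a+\varepsilon u_S$ at $S$, $a'+\varepsilon u_{S'}$ at $S'$, and $6u_B$ at every other $B$.
\end{lemma}
\begin{proof}
Let $I$ and $J$ be ideals giving the first and second covers. Apply Proposition~\ref{prop:intersection} with $j\in S\cap S'$. Choose minimal generators of $I$ and $J$. Let $C$ be generated by those of $I$ of degree other than $S'$ and those of $J$ of degree other than $S$. Then $O\subseteq C$. Since $S'\not\subseteq S$, we have $N_S\subseteq(I+O+E)_S\subseteq(C+E)_S$. Similarly, $N_{S'}\subseteq(C+E)_{S'}$. Thus $X$ lies in the ideal generated by $C$, by $E$, and by the generators of $N$ of degree other than $S$ and $S'$. This ideal has the stated bounds.
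\end{proof}

\begin{proposition}\label{prop:combine}
Let $r$ be $\varepsilon$-steep, and let $s,b\in\R^{\cS}$ satisfy $cr\le s\le b\le\Lambda cr$, where $c>0$ and $\Lambda^3\varepsilon\le1$. For $\cF\subseteq\cS$, let $u^{\cF}$ agree with $s$ on $\cF$ and with $b$ elsewhere. If $X$ is $u^{\cC}$-covered for every maximal noncrossing family $\cC$, then $X$ is $6^{|\cS|}s$-covered.
\end{proposition}
\begin{proof}
We show by induction on $|\cF|$ that $X$ is $6^{|\cF|}u^{\cF}$-covered. For noncrossing $\cF$ this follows from the hypothesis. Otherwise, choose $S,S'\in\cF$ that cross. The vector $u:=6^{|\cF|-1}u^{\cF\setminus\{S,S'\}}$ is $\Lambda^2\varepsilon$-steep by \eqref{eq:perturb}. Apply Lemma~\ref{lem:uncross} to the covers obtained for $\cF\setminus\{S'\}$ and $\cF\setminus\{S\}$. Since $\Lambda^2\varepsilon b\le s$, this gives the assertion for $\cF$.
\end{proof}

\section{Invariant ideals}\label{sec:invariant}

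Summing the translates of an ideal under a finite group $G$ costs a factor $|G|$. For $G=\fS_m$ we need a factor $e^{o(m)}$. The first lemma is the usual argument that an extremal subspace is unique and hence invariant; compare \cite{kempf,derksen}, and \cite{kp} for almost invariant subspaces.

\begin{lemma}\label{lem:core}
Let $P$ be a subspace of a finite-dimensional representation of a finite group $G$, and let $\lambda>0$. There are a $G$-stable subspace $U$ with $\dim U\le\lambda^{-1}\dim P$ and an element $g\in G$ such that the image of $P\cap gP$ modulo $U$ has dimension at most $\lambda\dim P$.
\end{lemma}
\begin{proof}
The function
\[ \varphi(U):=\lambda\dim U-\frac1{|G|}\sum_{g\in G}\dim(gP\cap U) \]
on subspaces is $G$-invariant and satisfies $\varphi(U+U')+\varphi(U\cap U')\le\varphi(U)+\varphi(U')$. It therefore has a largest minimizer $U$, which is $G$-stable. The inequality $\varphi(U)\le\varphi(0)$ bounds $\dim U$. The inequality $\varphi(U)\le\varphi(U+P)$ gives an element $g$ with $\dim(gP\cap(U+P))-\dim(gP\cap U)\le\lambda\dim P$.
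\end{proof}

\begin{proposition}\label{prop:invariant}
Let a finite group $G$ act linearly on each leg and fix the tensor $X$. Put $t:=\lceil\sqrt{\ln|G|}\rceil$. If $X$ is $r$-covered and $r$ is $|G|^{-2}$-admissible, then $X$ lies in a $G$-stable ideal $C$ with
\[ \beta(C)\le\exp\bigl(2^d(3t+1)\bigr)\,r. \]
\end{proposition}
\begin{proof}
Put $\lambda:=e^{-t}$. Order $\cS$ by nondecreasing cardinality, and treat its members in turn. We maintain a $G$-stable ideal $C$, subspaces $W_B\subseteq V_B$ that vanish for the degrees already treated, and a number $M$, such that
\[ X\in I:=C+(W_B:B\in\cS),\qquad\beta_B(C)+\dim W_B\le Mr_B. \]
Initially $C=0$ and $M=1$. To treat the degree $S$, choose $j\in S$ and replace $M$ by $e^tM$, so that $\dim W_S\le\lambda Mr_S$. Then perform the following step $t$ times.

For each $g\in G$, we have $X\in I\cap gI$. Apply Proposition~\ref{prop:intersection} to $I$, $gI$ and $Mr$, obtaining $O_g$, $E_g$ and $N_g$. The ideal $E:=\sum_{g,h\in G}hE_g$ is $G$-stable, and $\beta(E)\le Mr$. Let $P$ be the image of $W_S$ in $V_S/(C+E)_S$, and choose $U$ and $g$ by Lemma~\ref{lem:core}. Let $C'$ be generated by $C+E$ and the preimage of $U$. It is $G$-stable.

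All proper subsets of $S$ have been treated. Therefore $(N_g)_B\subseteq C'_B$ for every treated $B$, and the image of $(N_g)_S$ in $V_S/(C+E)_S$ lies in $P\cap gP$. Hence $(N_g)_S\subseteq C'_S+W'_S$ for a subspace $W'_S$ with $\dim W'_S\le\lambda\dim W_S$. For $B$ after $S$, let $W'_B$ be spanned by $W_B$, $gW_B$, and minimal generators of $N_g$ of degree $B$. Since $j\in S$, the ideal $O_g$ is contained in the ideal generated by $C$ and these later spaces. Thus $X\in C'+(W'_B)$. The required bounds hold for $C'$ and the $W'_B$ with $6M$ in place of $M$.

After $t$ steps, $\dim W_S\le\lambda^tMr_S\le Mr_S/|G|$. Adjoin $\sum_ggW_S$ to $C$, put $W_S:=0$, and double $M$. Treating $S$ has multiplied $M$ by $2e^t6^t\le e^{3t+1}$. There are fewer than $2^d$ degrees, and the proposition follows.
\end{proof}

\section{Small composition length from Steinberg idempotents}\label{sec:steinberg}

Put $V:=V_1\otimes\cdots\otimes V_k$ and
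\[ \Gamma:=\bigoplus_{n\ge0}\Gamma^n,\qquad\Gamma^n:=(V^{\otimes n})^{\fS_n}. \]
We regard the elements of $\Gamma^n$ as tensors with legs $V_j^{\otimes n}$, so that $T^{\boxtimes n}\in\Gamma^n$. Choose bases of the legs. They give coordinates $x_i$ on $V$, each of which is a product of linear forms on the legs.

We call an operator on $\Gamma$ \emph{elementary} if it is homogeneous and belongs to the algebra generated by two kinds of maps: contraction of one tensor position with some $x_i$, and shuffle product with a fixed element of some $\Gamma^c$. A contraction acts by linear maps on the legs. The shuffle product of $Z\in\Gamma^n$ with $Z'\in\Gamma^c$ is a sum of $\binom{n+c}c$ tensors isomorphic to $Z\boxtimes Z'$. Hence, for each elementary operator $Q$, there is a polynomial $\pi$ such that, for all $Y$, all $r$ and all $Z\in\Gamma^n$,
\begin{equation}\label{eq:elementary}
Y\boxtimes Z\text{ is $r$-covered}\quad\Longrightarrow\quad Y\boxtimes QZ\text{ is $\pi(n)r$-covered}.
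\end{equation}

\begin{proposition}\label{prop:steinberg}
Assume that $\dim V_1,\ldots,\dim V_d$ are at least two and nonzero in $K$, and that $\dim V_k\ge\dim V_{[d]}$. Let $\cC$ be a maximal noncrossing family and let $\delta>0$. For $S\in\cC$ and $n\ge0$, there are central idempotents $e_S$ of the image of $K[\fS_n]$ in $\End(V_S^{\otimes n})$ with the following properties.
\begin{enumerate}
\item For large $n$, the $\fS_n$-module $e_SV_S^{\otimes n}$ has length at most $\exp(\delta n)$.
\item With $\mathbf e:=\prod_{S\in\cC}e_S$, there are finitely many elementary operators $P_i$ and $Q_i$ such that $\sum_iP_i\mathbf eQ_i$ is the identity of $\Gamma$.
\end{enumerate}
\end{proposition}

Each $e_S$ acts on the legs in $S$ and commutes with simultaneous permutations of tensor positions on any larger set of legs. Since the members of $\cC$ are nested or disjoint, the $e_S$ commute with one another and preserve $\Gamma^n$.

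In characteristic zero we take $e_S:=1$; the length is then polynomial in $n$ by Schur--Weyl duality. For the rest of this section, assume that $\operatorname{char}(K)=p>0$.

\subsection{Steinberg blocks}
Let $q:=p^f$, and let $H$ be a product of special linear groups, with Weyl vector $\rho$, maximal torus $\mathbb T$ and $f$th Frobenius kernel $H_f$. Let $\St(H)$ be the simple module of highest weight $(q-1)\rho$. We use the following facts from \cite[Part II, Chapters 9, 10 and E]{jantzen}.
\begin{enumerate}
\item[(a)] The module $\St(H)$ is self-dual, and it is simple, projective and injective over $H_f$. Every $H_f$-module thus has a natural projection onto its Steinberg-isotypic part. On an $H$-module this projection is $H$-equivariant, and its image has the form $\St(H)\otimes M^{[f]}$.
\item[(b)] For each weight $\lambda$, there is an $H_f\mathbb T$-module $\widehat Z(\lambda)$ with character $e^\lambda\prod_{\alpha>0}\sum_{i=0}^{q-1}e^{-i\alpha}$. If $\lambda\equiv(q-1)\rho$ modulo $q$ times the weight lattice, its restriction to $H_f$ is $\St(H)$. The character of $\St(H)$ is that of $\widehat Z((q-1)\rho)$, and it is a Weyl character.
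\item[(c)] The indecomposable tilting modules $\mathsf T(\lambda)$ satisfy $\mathsf T((q-1)\rho+q\mu)\simeq\St(H)\otimes\mathsf T(\mu)^{[f]}$ for dominant $\mu$.
\end{enumerate}
We also use that $K[\fS_n]\to\End_{\SL(W)}(W^{\otimes n})$ is surjective in every characteristic (cf. \cite[Theorem 4.1]{dp}).

Let $e_S$ be the projection in (a) for $H=\SL(V_S)$. On $V_S^{\otimes n}$ it commutes with both $\SL(V_S)$ and $\fS_n$. It is therefore a central element of the image of $K[\fS_n]$. The following use of tilting modules is similar to that in \cite{cot}.

\begin{proof}[Proof of Proposition~\ref{prop:steinberg}(1)]
Put $a:=\dim V_S$ and $M:=e_SV_S^{\otimes n}$. The algebra $K[\fS_n]$ surjects onto $\End_{\SL(V_S)}(M)$. The multiplicity in $M$ of a simple module over this endomorphism algebra is the rank of the corresponding primitive idempotent. The length of $M$ is thus the sum of the dimensions of its pairwise nonisomorphic indecomposable $\SL(V_S)$-summands.

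These summands are tilting modules. By (a), their highest weights have the form $(q-1)\rho+q\mu$, where $\mu=\sum_i\mu_i\omega_i$ is dominant and $\sum_ii\mu_i\le n/q$. The module $\mathsf T(\mu)$ is a summand of $\bigotimes_i(\bigwedge^iV_S)^{\otimes\mu_i}$, so its dimension is at most $a^{n/q}$. By (c), the length is at most
\[ (n+1)^a\,q^{a(a-1)/2}\,a^{n/q}. \]
It suffices to fix $q$ with $\ln(\dim V_{[d]})<\delta q$.
\end{proof}

\subsection{Recovering the identity}

\begin{lemma}\label{lem:nonzero}
The operator $\mathbf e$ is nonzero on $\Gamma$.
\end{lemma}
\begin{proof}
For $S\in\cC$, put $\mathbf e_S:=\prod_{A\in\cC,\,A\subseteq S}e_A$. We show by induction that $\mathbf e_S$ is nonzero on $\St(\SL(V_S))$. For a singleton it is the identity. Otherwise, put $H:=\prod_A\SL(V_A)$, where $A$ runs over the children of $S$. Order the product basis of $V_S$ lexicographically. Each positive root $\alpha$ of $H$ is then the restriction of at least two positive roots of $\SL(V_S)$. In the product formula of (b) for $\St(\SL(V_S))$, set aside one factor for each $\alpha$ and expand the others. This writes the restricted character as a sum of characters of modules $\widehat Z(\lambda)$ for $H$. The weights $\lambda$ that occur include
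\[ \lambda_0-\sum_{\alpha>0}n_\alpha\alpha\qquad(0\le n_\alpha<q) \]
for some $\lambda_0$. The root lattice of $H$ has index $\dim V_S$ in the weight lattice, and this index is prime to $p$. These weights therefore represent every class modulo $q$, including that of $(q-1)\rho$. Characters determine the composition factors of $H_f\mathbb T$-modules. So $\St(H)$ is a composition factor, and hence a summand, of $\St(\SL(V_S))$ over $H_f$. On this summand $\mathbf e_S$ acts as $\bigotimes_A\mathbf e_A$, which is nonzero by induction.

Finally, $\dim V_k\ge\dim V_{[d]}$. By the Cauchy formula, the character of $\Gamma^n$ for $\SL(V_{[d]})$ is a sum of Weyl characters, in which every partition of $n$ with at most $\dim V_{[d]}$ rows occurs. Thus $\St(\SL(V_{[d]}))$ is a composition factor of some $\Gamma^n$, and hence a summand over the Frobenius kernel.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steinberg}(2)]
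The graded dual of $\Gamma$ is the polynomial ring $R:=K[x_i]$. The Frobenius kernels act trivially on $R':=K[x_i^q]$. Hence the transpose of $\mathbf e$ is a nonzero idempotent of degree zero in $\End_{R'}(R)$, which is a matrix algebra over $R'$. The entries of a nonzero idempotent matrix generate a nonzero ideal equal to its own square. In the Noetherian domain $R'$, this is the unit ideal. The transpose of $\mathbf e$ therefore generates $\End_{R'}(R)$ as a two-sided ideal.

This algebra is generated by the multiplications by the $x_i$ and the divided derivatives $\partial_i^{(l)}$ with $l<q$. Their transposes are contractions and shuffle products, respectively. Write the identity as an element of the two-sided ideal, take its component of degree zero, and transpose.
\end{proof}

\section{Equivariant contractions and the noncrossing inequality}\label{sec:contraction}

\begin{lemma}\label{lem:contraction}
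Let $Y$ have legs $U_j$ and let $Z$ have legs $M_j$. Let a group $G$ act linearly on each $M_j$ and trivially on each $U_j$. Let $I$ and $L$ be $G$-stable ideals with $Y\boxtimes Z\in I$ and $Z\notin L$. Then $Y$ lies in an ideal $J$ such that
\[ \forall\,S\in\cS,\quad\beta_S(J)\le\dim\Hom_G(I_S/I_S^<,\,M_S/L_S). \]
\end{lemma}
\begin{proof}
Let $J$ be generated by the contractions $(\mathrm{id}\otimes\phi)(w)$ with $S\in\cS$, $w\in I_S$ and $\phi\in L_S^\perp$. There are $\phi\in L_{[d]}^\perp$ and $\psi\in M_k^*$ with $(\phi\otimes\psi)(Z)=1$. Contracting $Y\boxtimes Z$ with them shows that $Y\in J$.

If $\phi\in L_S^\perp$, $\varnothing\ne A\subsetneq S$ and $z\in M_{S\setminus A}$, then $\phi(\,\cdot\otimes z)\in L_A^\perp$. So contraction with $\phi$ maps $I_S^<$ into $J_S^<$. We obtain a $G$-equivariant map
\[ I_S/I_S^<\longrightarrow(J_S/J_S^<)\otimes(M_S/L_S), \]
and the contractions of its image span $J_S/J_S^<$. Composition with linear forms therefore embeds $(J_S/J_S^<)^*$ in the stated space of homomorphisms.
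\end{proof}

\begin{theorem}\label{thm:removal}
Let $\cC$ be a maximal noncrossing family and let $\delta>0$. For every sufficiently large $m$, there are $\varepsilon,M>0$ with the following property. Let $\sigma\in\R_{>0}^{\cC}$ be such that $T^{\boxtimes m}$ is not $\sigma$-covered. If $r$ is $\varepsilon$-admissible and $Y\boxtimes T^{\boxtimes m}$ is $r$-covered, then $Y$ is $r'$-covered, where
\[ r'_S:=\begin{cases}e^{\delta m}\,r_S/\sigma_S,&S\in\cC,\\ Mr_S,&S\notin\cC.\end{cases} \]
\end{theorem}
\begin{proof}
Enlarge the legs of $T$ so that Proposition~\ref{prop:steinberg} applies, and use it with $\delta/4$. Then $T^{\boxtimes m}=\sum_iP_i\mathbf eQ_iT^{\boxtimes m}$. By \eqref{eq:elementary}, there is a number $\pi$, polynomial in $m$ and independent of $\sigma$, $r$ and $Y$, such that one of the tensors $Z:=Q_iT^{\boxtimes m}$ satisfies
\begin{equation}\label{eq:choice}
\mathbf eZ\text{ is not $(\sigma/\pi)$-covered},\qquad Y\boxtimes Z\text{ is $\pi r$-covered}.
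\end{equation}
Here $Z\in\Gamma^n$, and $|n-m|\le c$ for a constant $c$. Put
\[ G:=\fS_n,\quad M_j:=V_j^{\otimes n},\quad\ell:=e^{\delta n/4},\quad\varepsilon:=((m+c)!)^{-2}. \]
By Proposition~\ref{prop:invariant}, the tensor $Y\boxtimes Z$ lies in a $G$-stable ideal $I$ with $\beta(I)\le\kappa\pi r$, where $\ln\kappa=O(\sqrt{m\ln m})$.

We define a $G$-stable ideal $L$ for the legs $M_j$ by induction on $|S|$. For $S\notin\cC$, put $L_S:=L_S^<$. For $S\in\cC$, put
\[ \tau_S:=\frac{\sigma_S}{\pi\ell},\qquad L_S^0:=L_S^<+(1-e_S)M_S, \]
and let $L_S/L_S^0$ be the largest submodule of $M_S/L_S^0$ whose composition factors all have dimension at most $\tau_S$. The module $M_S/L_S^0$ has length at most $\ell$. Hence $\dim(L_S/L_S^0)\le\sigma_S/\pi$. Moreover, $M_S/L_S$ has length at most $\ell$, and all its simple submodules have dimension greater than $\tau_S$.

We claim that $Z\notin L$. For $S\in\cC$, put $\mathbf e_S:=\prod_{A\in\cC,\,A\subseteq S}e_A$ as before, and let $L'$ be generated by the spaces $\mathbf e_SL_S$. Since $L$ is generated in degrees belonging to $\cC$, the space $L_S^<$ is the sum of the $L_A\otimes M_{S\setminus A}$ over the children $A$ of $S$. For such a child, $(\mathbf e_AL_A)\otimes M_{S\setminus A}$ is $G$-stable. It is therefore stable under $e_S$, which comes from $K[G]$. It follows that $\mathbf e_SL_S^0\subseteq(L')_S^<$, and so $\beta(L')\le\sigma/\pi$. If $Z\in L$, then $\mathbf eZ\in L'$, which contradicts \eqref{eq:choice}.

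Apply Lemma~\ref{lem:contraction}. Let $S\in\cC$. Only the composition factors of $I_S/I_S^<$ of dimension greater than $\tau_S$ have nonzero maps to $M_S/L_S$. There are at most $\beta_S(I)/\tau_S$ of them, and for each the space of such maps has dimension at most $\ell$. By left exactness of $\Hom$,
\[ \beta_S(J)\le\frac{\ell\beta_S(I)}{\tau_S}\le\kappa\pi^2\ell^2\,\frac{r_S}{\sigma_S}\le e^{\delta m}\frac{r_S}{\sigma_S} \]
for large $m$. For $S\notin\cC$, the bound $\beta_S(J)\le\beta_S(I)\dim M_S$ provides the constant $M$.
\end{proof}

If $r$ is supported on $\cC$, then so is $r'$, and the theorem can be iterated.

\begin{lemma}\label{lem:iterate}
Let $T_1,\ldots,T_s$ be nonzero tensors, let $g^i\in\cP_{\cC}(T_i)$, and let $t_i>0$. Let $g\in\R^{\cC}$ satisfy $g_S<\sum_it_ig^i_S$ for all $S\in\cC$. If $n_i=t_in+O(1)$, then $T_1^{\boxtimes n_1}\boxtimes\cdots\boxtimes T_s^{\boxtimes n_s}$ is not $e^{ng}$-covered for large $n$.
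\end{lemma}
\begin{proof}
Choose $\delta>0$ with $g_S+\sum_it_i(\delta-g^i_S)<0$ for all $S\in\cC$. Choose $m_i$ large enough for Theorem~\ref{thm:removal}, and such that $T_i^{\boxtimes m_i}$ is not $e^{m_ig^i}$-covered. Starting from an $e^{ng}$-cover, remove $\lfloor n_i/m_i\rfloor$ factors $T_i^{\boxtimes m_i}$ for each $i$. What remains is a nonzero tensor, covered by a vector that tends to zero with $n$. This is impossible for large $n$.
\end{proof}

\begin{corollary}\label{cor:noncrossing}
Let $g\in\R^{\cC}$ satisfy $\theta\cdot g<\ln F^\theta(T)$ for every $\theta\in\Theta$ supported on $\cC$. Then $T^{\boxtimes n}$ is not $e^{ng}$-covered for any sufficiently large $n$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:iterate}, it suffices to show that $g$ lies in the open convex set $\operatorname{conv}(\cP_{\cC}(T))-\R_{>0}^{\cC}$. Otherwise, a nonzero linear form separates $g$ from this set. It has nonnegative coefficients, so it may be scaled to a probability vector $\theta$. Proposition~\ref{prop:support} then gives $\ln F^\theta(T)\le\theta\cdot g$, a contradiction.
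\end{proof}

\begin{corollary}\label{cor:spectral}
For every $\theta\in\Theta$, the function $F^\theta$ is a universal spectral point.
\end{corollary}
\begin{proof}
Monotonicity and submultiplicativity follow from the definition. Lemma~\ref{lem:iterate}, with $s=2$ and $t_1=t_2=1$, and Proposition~\ref{prop:support} give supermultiplicativity. We have $s=\PR(\langle s\rangle)\le\mu_\theta(\langle s\rangle)\le s$, so $F^\theta(\langle s\rangle)=s$. Finally,
\[ (T\oplus T')^{\boxtimes n}\simeq\bigoplus_{a=0}^n\Bigl\langle\binom na\Bigr\rangle\boxtimes T^{\boxtimes a}\boxtimes(T')^{\boxtimes(n-a)}. \]
Subadditivity of $\mu_\theta$ gives $F^\theta(T\oplus T')\le F^\theta(T)+F^\theta(T')$. Projecting onto the best summand gives $F^\theta(T\oplus T')^n\ge(F^\theta(T)+F^\theta(T'))^n/(n+1)$, and hence the opposite inequality.
\end{proof}

\begin{remark}\label{rem:quantum}
Let $K=\mathbb C$, and let $\theta$ be supported on $\cC$. The isotypic projectors of $\fS_n$ on the spaces $V_S^{\otimes n}$, $S\in\cC$, commute. They split $T^{\boxtimes n}$ into components indexed by tuples of partitions $(\lambda^S)$. The logarithm of the upper quantum functional of \cite{cvz} is the supremum $E^\theta$ of $\sum_S\theta_SH(\lambda^S/n)$ over all $n$ and all nonzero components, where $H$ denotes entropy. There are polynomially many components, and their $S$-ranks are at most $e^{nH(\lambda^S/n)+o(n)}$. So $\ln F^\theta(T)\le E^\theta$.

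Conversely, fix a nonzero component $(\lambda^S)$. By the Littlewood--Richardson rule, $T^{\boxtimes ns}$ has a nonzero component $(\eta^S)$ with each $\eta^S$ dominated by $s\lambda^S$. The corresponding simple modules have dimension at least $e^{nsH(\lambda^S/n)-o(s)}$. The projector onto this component kills any stable ideal generated in degrees $S\in\cC$ by modules of smaller dimension. Propositions~\ref{prop:invariant} and~\ref{prop:support} now give $\ln F^\theta(T)\ge E^\theta$. Over $\mathbb C$, Corollary~\ref{cor:spectral} is thus the theorem of \cite{vz}.
\end{remark}

\section{From noncrossing families to arbitrary bipartitions}\label{sec:all}

\subsection{Removing one block at a time}
The parameter $\eta$ in the next statement is needed only for Corollary~\ref{cor:symmetric}.

\begin{proposition}\label{prop:all}
Let $h\in\R$ and $\eta\ge0$, and define $g\in\R^{\cS}$ by $g_S:=h+3^{d-|S|}\eta$. Suppose that $\theta\cdot g<\ln F^\theta(T)$ for every $\theta\in\Theta$. Then, for every $\delta>0$ and all sufficiently large $n$, the tensor $T^{\boxtimes n}$ is not $e^{-3\delta n}e^{ng}$-covered.
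\end{proposition}
\begin{proof}
Fix $m$ so large that $6^{|\cS|}\le e^{\delta m}$ and that, for every maximal noncrossing family $\cC$, Theorem~\ref{thm:removal} applies with $\sigma:=(e^{mg_S})_{S\in\cC}$. This is possible by Corollary~\ref{cor:noncrossing}. Choose $\varepsilon$ and $M$ that serve for all $\cC$. Increase $M$ so that $M\ge\max_Se^{\delta m-mg_S}$. Put $c:=\min_Se^{\delta m-mg_S}$ and $\Lambda:=M/c$, and decrease $\varepsilon$ so that $\Lambda^3\varepsilon\le1$.

Suppose that $r$ is $\varepsilon$-steep and that $Y\boxtimes T^{\boxtimes m}$ is $r$-covered. Theorem~\ref{thm:removal} gives the hypothesis of Proposition~\ref{prop:combine} for $Y$, with $s_S:=e^{\delta m-mg_S}r_S$ and $b:=Mr$. Consequently,
\begin{equation}\label{eq:step}
Y\text{ is covered by }\bigl(e^{2\delta m-mg_S}r_S\bigr)_{S\in\cS}.
\end{equation}

Put $t:=c_0/\varepsilon$. For integers $0\le i\le n/m$, define
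\[ r^{(i)}_S:=t^{3^{d-|S|}}\exp\bigl((n-im)g_S-3\delta n+2\delta im\bigr). \]
This is a scalar multiple of the vector of Example~\ref{ex:steep} with parameter $te^{(n-im)\eta}$, so it is $\varepsilon$-steep. If $T^{\boxtimes n}$ is $e^{-3\delta n}e^{ng}$-covered, then it is $r^{(0)}$-covered. By \eqref{eq:step}, each $T^{\boxtimes(n-im)}$ is then $r^{(i)}$-covered. For $i=\lfloor n/m\rfloor$, the entries of $r^{(i)}$ are $O(e^{-\delta n})$. Since every power of $T$ is nonzero, this is impossible for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{subsec:elementary}, the $F^\theta$ are unchanged by algebraic extensions, and we may assume that $K$ is algebraically closed and $T\ne0$. Let $\theta$ attain the minimum in \eqref{eq:main}. By \eqref{eq:upper}, the upper limit of $\PR(T^{\boxtimes n})^{1/n}$ is at most $F^\theta(T)$, and this bound uses only the support of $\theta$.

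Let $h<\ln F^\theta(T)$ and $\delta>0$. Proposition~\ref{prop:all}, with $\eta=0$, gives $\PR(T^{\boxtimes n})>e^{(h-3\delta)n}$ for large $n$. This proves \eqref{eq:main}. The $F^\theta$ are spectral points by Corollary~\ref{cor:spectral}, and a minimum of multiplicative functions is supermultiplicative.
\end{proof}

\subsection{Other ranks and symmetric tensors}
For a tensor $X$, let $Z(X)\subseteq\mathbb A$ be the variety on which the $V_k$-valued function $X$ vanishes. The \emph{geometric rank} $\GR(X)$ is its codimension. Over a finite field $K$, the \emph{analytic rank} is $\AR(X):=-\log_{|K|}(|Z(X)(K)|/|\mathbb A(K)|)$.

\begin{corollary}\label{cor:analytic}
Over every field, $\GR(T^{\boxtimes n})^{1/n}$ converges to $\min_{\theta\in\Theta}F^\theta(T)$. Over every finite field, so does $\AR(T^{\boxtimes n})^{1/n}$.
\end{corollary}
\begin{proof}
Over an algebraically closed field, $\GR\le\PR\le c\,\GR$ with $c$ depending only on $k$ (cf. \cite{cm}). Over a finite field, $\AR\le\PR\le c\,\AR\cdot\ln(2+\AR)$ with $c$ depending only on $k$ and the field (cf. \cite{mz}). Apply Theorem~\ref{thm:main}.
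\end{proof}

\begin{corollary}\label{cor:symmetric}
Let $T$ be a tensor over an arbitrary field. Suppose that there is a primitive permutation group on $[d]$ each of whose elements, acting on the first $d$ legs, carries $T$ to an isomorphic tensor. Then
\[ \lim_{n\to\infty}\PR(T^{\boxtimes n})^{1/n}=\lim_{n\to\infty}\SR(T^{\boxtimes n})^{1/n}. \]
In particular, this holds for symmetric and for alternating tensors.
\end{corollary}
\begin{proof}
Assume that $T\ne0$, and fix $\eta>0$. Let $h$ be the minimum over $\Theta$ of $\ln F^\theta(T)-\eta\sum_S3^{d-|S|}\theta_S$, and let $\theta$ attain it. Put $g_S:=h+3^{d-|S|}\eta$, so that $\theta\cdot g=\ln F^\theta(T)$. We take covers over $\overline K$. By Proposition~\ref{prop:all}, applied with $h$ slightly decreased, $T^{\boxtimes n}$ is not $e^{-\gamma n}e^{ng}$-covered for any fixed $\gamma>0$ and large $n$.

Suppose that $\theta_S>0$ for some $S$ with $2\le|S|<d$. By primitivity, some image $S'$ of $S$ crosses $S$. Choose $\alpha,\alpha'>0$ with $\alpha<\theta_S\alpha'$ and $3(\alpha+\alpha')<\eta$. Let $g'$ be obtained from $g$ by adding $\alpha'$ at $S$ and subtracting $\alpha$ elsewhere. Then $\theta\cdot g'>\ln F^\theta(T)$. By Proposition~\ref{prop:support}, $T^{\boxtimes n}$ is $e^{ng'}$-covered for large $n$. By symmetry, the same holds with $S'$ in place of $S$.

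Put $u_B:=e^{n(g_B+\alpha')}$ for $B\in\{S,S'\}$, and $u_B:=e^{n(g_B-\alpha)}$ otherwise. By Example~\ref{ex:steep} and \eqref{eq:perturb}, the vector $u$ is $c_0e^{n(2\alpha+2\alpha'-\eta)}$-steep for large $n$. Lemma~\ref{lem:uncross} now shows that $T^{\boxtimes n}$ is $6e^{-\alpha n}e^{ng}$-covered for large $n$, a contradiction.

Thus $\theta$ is supported on the singletons and $[d]$, and so $\SR\le\mu_\theta$ over $K$. Hence
\[ \limsup_{n\to\infty}\SR(T^{\boxtimes n})^{1/n}\le F^\theta(T)\le e^{h+3^d\eta}\le e^{3^d\eta}\min_{\theta'\in\Theta}F^{\theta'}(T). \]
Let $\eta$ tend to zero, and use $\PR\le\SR$ together with Theorem~\ref{thm:main}.
\end{proof}

\end{document}
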